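# Anderson localization for analytic quasiperiodic Schrödinger operators at every Diophantine frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real analytic potential on the circle and every Diophantine frequency, we prove Anderson localization throughout the region of positive Lyapunov exponent, for all phases outside a set of Hausdorff dimension zero. No frequency is excluded, and there is no assumption on the coupling, shape, symmetry or acceleration. We deduce that the integrated density of states is absolutely continuous in the same region.

## 1. Introduction

Let $v:\mathbb T=\mathbb R/\mathbb Z\to\mathbb R$ be real analytic. Let $\alpha$ be Diophantine: $\operatorname{dist}(k\alpha,\mathbb Z)\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\ne0$. On $\ell^2(\mathbb Z)$ consider
$$(H_\theta u)(k)=u(k+1)+u(k-1)+v(\theta+k\alpha)u(k),$$
with spectrum $\Sigma$ and Lyapunov exponent $L(E)$.

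**Theorem 1.** There is a set $\mathcal X\subset\mathbb T$ of Hausdorff dimension zero with the following property. If $\theta\notin\mathcal X$, $E\in\mathbb R$ and $L(E)>0$, then every nonzero polynomially bounded solution of $H_\theta u=Eu$ satisfies
$$\lim_{|k|\to\infty}\frac{\log(|u(k)|+|u(k+1)|)}{|k|}=-L(E).$$
In particular, $H_\theta$ has pure point spectrum in $\{L>0\}$, with exponentially decaying eigenfunctions.

**Theorem 2.** The integrated density of states is absolutely continuous on $\{L>0\}$.

For nonconstant $v$, the potential $\lambda v$ has $L>0$ everywhere once $|\lambda|>\lambda_0(v)$ [SS]. Theorem 1 therefore gives localization for every Diophantine $\alpha$ above a coupling threshold independent of $\alpha$. Exceptional phases cannot be avoided, since for even $v$ a dense $G_\delta$ set of phases has no eigenvalues [JS]. We do not describe $\mathcal X$ arithmetically, and we do not treat Liouville frequencies.

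**Earlier results.** These fall into three groups.

* *Frequencies are excluded.* Bourgain and Goldstein [BG] proved localization for general analytic $v$ with $L>0$, after removing an unspecified null set of frequencies. Goldstein and Schlag [GS2] proved absolute continuity of the density of states for almost every frequency.
* *The potential is special.* Fixed-frequency localization is known for the almost Mathieu operator [J1] and for acceleration one [HS, GJ]. It is also known for large $C^2$ cosine-type potentials [Si, FSW, FV], with an arithmetic set of phases in the even case by Ge, You and Zhao [GYZ].
* *The coupling is large depending on $\alpha$.* Here Eliasson [E] proved pure point spectrum for almost every phase. In 2026, Cao, Shi and Zhang [CSZ] and Li, Wang, You and Zhou [LWYZ] proved exponential localization for almost every phase. The latter also proved absolute continuity of the density of states.

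To my knowledge, localization for general analytic $v$ at a given Diophantine frequency, assuming only $L>0$, was open even for almost every phase. See [J2] and the introductions of [CSZ, LWYZ].

**Method.** At each energy, the resonant complex phases lie on boundedly many orbits $\zeta_j(E)+\alpha\mathbb Z$. A double resonance is a near collision of two orbits. The difficulty is that two orbits might move in parallel and collide over a whole interval of energies. At large coupling this is excluded by transversality inherited from $v$, which is unavailable here. We use two new arguments instead.

1. A collision on a set of energies that is not extremely small propagates to a complex disc of fixed size (§5).
2. Consequently, having a distant resonant partner on the left, or on the right, is constant along an eigenvalue branch (§6). We make an orbit of maximal slope with a left partner cross an orbit of minimal slope with a right partner. This forces two ordered eigenvalues of a Jacobi matrix to exchange order (§7).

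Several ingredients come from earlier work. The study of zeros of determinants and their gluing is from [GS2, GS3, HS], and resultants were used in [E, GS2, CSZ]. Eigenvalue separation is from [FSW]. Nonresonant annuli are chosen by pigeonholing as in [CSZ, HSY]. Crossings of opposite slopes were used to open gaps in [GS3, HSY].

## 2. Preliminaries

For an integer interval $\Lambda=[a,b]$, let $H_\Lambda(\theta)$ be the restriction of $H_\theta$, and put
$$A(\theta,E)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad A_\Lambda=A(\theta+b\alpha,E)\cdots A(\theta+a\alpha,E),\qquad A_n=A_{[0,n-1]}.$$
The upper left entry of $A_\Lambda$ is $f_\Lambda=\det(E-H_\Lambda(\theta))$. Let $L(E,y)$ be the Lyapunov exponent on $\operatorname{Im}\theta=y$.

Distances between phases are taken in $\mathbb C/\mathbb Z$. For a disc $D$, $\lambda D$ is its concentric dilate. For $0<\beta\le1$, the *$\beta$-content* $\mathcal H^\beta(G)$ is the infimum of $\sum r_j^\beta$ over covers of $G$ by discs of radii $r_j$. It is countably subadditive.

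We use the following known facts.

**(F1)** Let $E$ be real and $\varepsilon>0$. By unique ergodicity, $\|A_n(\theta,E')\|\le C_\varepsilon e^{(L(E)+\varepsilon)n}$ for all $n$, provided $|\operatorname{Im}\theta|+|E'-E|$ is small. For large $n$, the real $\theta$ with $\|A_n(\theta,E)\|<e^{(L(E)-\varepsilon)n}$ have measure at most $e^{-n^c}$ [BG].

**(F2)** [A] The function $L(E,\cdot)$ is convex and piecewise affine, with slopes in $2\pi\mathbb Z$. It is even for real $E$. Where it is positive and locally affine, the cocycle is uniformly hyperbolic, with analytic invariant directions. The right slope at $0$ is $2\pi\omega(E)$, and the *acceleration* $\omega$ is upper semicontinuous.

**(F3)** (Avalanche principle [GS1, GS2].) Let $g_1,\dots,g_n\in SL(2,\mathbb C)$ satisfy $\|g_j\|\ge\mu>n$ and $\|g_{j+1}\|\|g_j\|<\mu^{1/2}\|g_{j+1}g_j\|$, with $\mu$ large. Then
$$\log\|g_n\cdots g_1\|=\sum_{j=1}^{n-1}\log\|g_{j+1}g_j\|-\sum_{j=2}^{n-1}\log\|g_j\|+O(n/\mu).$$

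**(F4)** (Cartan's estimate [Le, Lecture 11].) Let $D$ have radius at most $1$, and let $u\le0$ be subharmonic on $4D$. Suppose $u\le-A$ on a subset of $D$ of $\beta$-content at least $e^{-K}$, where $K\ge1$. Then $u\le-A/(C_\beta K)$ on $D$.

**(F5)** The points $k\alpha$, $0\le k<\ell$, have discrepancy $O(\ell^{-c})$. Koksma's inequality, applied to the logarithm truncated at $-C\log\ell$, gives for $|\operatorname{Im}z|\le1$
$$\sum_{0\le k<\ell,\ k\ne k_0}\log|2\sin\pi(z-k\alpha)|=\pi\ell|\operatorname{Im}z|+O(\ell^{1-c}),$$
where $k_0$ minimizes $|z-k\alpha|$.

**(F6)** [GJY, HSY] The set $\Sigma\cap\{L>0\}$ contains no interval. Since these references are recent preprints, the Appendix includes a proof.

### The local setting

Fix a real $E_0$ with $L_0=L(E_0)>0$, and put $d=2\omega(E_0)$. Constants $c,C$ depend only on $v,\alpha,E_0$ unless indicated, and all scales are large.

Choose a small $y_0<L_0/(1000(3d+1))$ and let $\mathbb S=\{|\operatorname{Im}\theta|\le y_0\}$. By (F1) and (F2), there is a complex disc $D_0$ centred at $E_0$ such that for $E\in D_0$
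$$\|A_n\|\le Ce^{1.001L_0n}\quad(|\operatorname{Im}\theta|\le2y_0),\qquad \|A_n\|\ge ce^{0.999L_0n}\quad(y_0/2\le|\operatorname{Im}\theta|\le2y_0),$$
with uniform hyperbolicity in the second region.

We average over boundary conditions. For $p=(p_1,p_2)$ put
$$F^p_\Lambda=(1,p_2)A_\Lambda(1,p_1)^{\mathsf T},\qquad F^p_n=F^p_{[0,n-1]}.$$
On $\partial\mathbb S$ we have $A_n=\lambda_n(\theta)\big(\mathbf u(\theta+n\alpha)\mathbf w(\theta)^{\mathsf T}+o(1)\big)$. Here $\lambda_n$ has winding number $\mp\omega(E_0)n$ on $\operatorname{Im}\theta=\pm y_0$. At $E_0$, the directions of $\mathbf u$ and $\mathbf w$ trace finitely many analytic curves.

Hence there is a set $P_0$, the union of a small closed disc and its conjugate, such that $(1,z)$ annihilates none of these directions for $z\in P_0$. Give $P=P_0\times P_0$ normalized Lebesgue measure. After shrinking $D_0$, for $p\in P$, $E\in D_0$ and large $n$:

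* $|F_n^p|\ge c\|A_n\|$ near $\partial\mathbb S$;
* the multiset $Z^p_n(E)$ of zeros of $F_n^p(\cdot,E)$ in $\mathbb S$ has $dn+O(1)$ elements, by the argument principle.

At any fixed $(\theta,E)$, the probability that $|F^p_\Lambda|\le\varepsilon\|A_\Lambda\|$ is $O(\varepsilon)$.

Call $\theta$ *$t$-regular* at $E$ if $\|A_{2t}(\theta,E)\|\ge e^{1.9L_0t}$.

**Lemma 1.** For $E_1\in D_0$ there is a set $X_t(E_1)\subset\{|\operatorname{Im}\theta|\le y_0/2\}$ of at most $C$ points with the following property. If $|E-E_1|\le e^{-Ct}$, $|\operatorname{Im}\theta|\le2y_0$, and $\theta$ is not $t$-regular at $E$, then $|\theta-x-k\alpha|\le e^{-ct}$ for some $x\in X_t(E_1)$ and $|k|\le t$.

*Proof.* Such a $\theta$ has $\|A_{2t}(\theta,E_1)\|\le2e^{1.9L_0t}$, so $|\operatorname{Im}\theta|<y_0/2$. Fix $p$, and let $F=F^p_{3t}(\cdot,E_1)$ have zeros $z_j\in\mathbb S$. Then $|F(\theta-k\alpha)|\le e^{2.91L_0t}$ for $0\le k<t$, while $|F|\ge e^{2.99L_0t}$ on $\partial\mathbb S$.

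The function $g(z)=\log|\sin\pi z|-\log|\sin\pi(z-4\mathrm iy_0)|$ is nonpositive for $|\operatorname{Im}z|\le2y_0$. The minimum principle for the harmonic function $\log|F|-\sum_jg(\cdot-z_j)$ gives
$$\sum_j|g(\theta-k\alpha-z_j)|\ge0.08L_0t\qquad(0\le k<t).$$
Suppose at least half of the points $\theta-k\alpha$ were farther than $\frac12e^{-ct}$ from all zeros. Summing over them and using (F5) for each $j$ would give
$$0.04L_0t^2\le(3d+1)(13y_0+2c)t^2,$$
which is false for small $c$.

So the orbit segment of $\theta$ passes within $\frac12e^{-ct}$ of at least $t/2$ distinct zeros. Take a maximal family of such $\theta$ whose sets of nearby zeros are disjoint. It has at most $6d+2$ members, and every other such $\theta$ shares a zero with one of them. ∎

## 3. Analysis on a small polydisc

Fix a large *range* $R$ and a *centre* $(\theta_0,E_1)\in\mathbb S\times\frac12D_0$. Intervals in this section lie in $[-R,R]$. Write $x\asymp y$ if $R^{-C}\le|x/y|\le R^C$. With constants $1\ll C_1\ll C_2\ll C_3$, put
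$$t=\lceil C_1\log R\rceil,\quad \rho=R^{-C_2},\quad t'=\lceil C_3\log R\rceil,\quad \ell_0=\lceil\log^2R\rceil,$$
$$U=\{|\theta-\theta_0|\le\rho,\ |E-E_1|\le\rho\},\qquad B=D(\theta_0,\rho/R),\qquad a_\Lambda=\sup_U\|A_\Lambda\|.$$

A site $k$ is *singular* if $\theta_0+k\alpha$ is not $t$-regular at $E_1$. By Lemma 1 and the Diophantine condition, the singular sites lie in $O(1)$ intervals of length $O(\log R)$.

An interval $\Lambda$ is *regular at* $(\theta,E)$ if $\theta+k\alpha$ is $t'$-regular at $E$ for all $k\in\Lambda$. By Lemma 1, for each $E$ the disc $B$ contains a point at which $[-R,R]$ is regular.

Attach vectors $\mathbf p,\mathbf q$, of norm comparable to $1$, to the left and right ends of $\Lambda$. Put
$$h_\Lambda=\mathbf q^{\mathsf T}A_\Lambda\mathbf p/a_\Lambda.$$
Unless stated otherwise, both vectors are $(1,0)^{\mathsf T}$, so that $h_\Lambda=f_\Lambda/a_\Lambda$. The left end is *good* at a point of $U$ if $\|A_\Gamma\mathbf p\|\asymp a_\Gamma$ there, where $\Gamma$ consists of the first $\ell_0$ sites. The right end is good if $\|\mathbf q^{\mathsf T}A_\Gamma\|\asymp a_\Gamma$ for the last $\ell_0$ sites.

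**Lemma 2.**

(a) If $\Gamma$ has no singular site, then $\|A_\Gamma-A_\Gamma(\theta_0,E_1)\|\le a_\Gamma/R$ on $U$.

(b) We have $\|A_\Lambda\|\asymp a_\Lambda$ at every point of $U$ where $\Lambda$ is regular. Also $a_\Lambda\ge R^{-C}e^{c|\Lambda|}$, and $a_{\Lambda\cup\Lambda'}\asymp a_\Lambda a_{\Lambda'}$ for adjacent intervals.

(c) Suppose $|\Lambda|\ge2\ell_0$ and $\|A_\Lambda\|\asymp a_\Lambda$ at some point. If the left end is good there, then $\|A_\Lambda\mathbf p\|\asymp a_\Lambda$, and similarly on the right. If both ends are good, then $h_\Lambda\asymp1$.

*Proof.* On an interval of $t$-regular sites, apply (F3) to blocks of length $t$. It gives the growth and multiplicativity statements of (b) for the pointwise norms. The same holds with $t'$.

For (a), expand $A_\Gamma$ in the perturbations of its factors from their values at the centre. The terms with $j$ perturbations sum to at most $(R^C\rho)^j\|A_\Gamma(\theta_0,E_1)\|$, with $C$ independent of $C_2$.

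For (b), delete the singular intervals from $\Lambda$, leaving $O(1)$ intervals $\Gamma$. At a point where $\Lambda$ is regular,
$$a_\Lambda\le R^C\prod a_\Gamma\le R^C\prod\|A_\Gamma\|\le R^C\|A_\Lambda\|.$$
The other assertions follow by evaluating at a point where $[-R,R]$ is regular.

For (c), the matrix of an end segment is within $1$ of a rank-one matrix. Replacing it by that matrix changes $A_\Lambda$ by at most $R^Ce^{-c\ell_0}a_\Lambda$. After the replacement the assertions are immediate. ∎

Call a holomorphic function $h$ on $D(\theta_0,\rho)$ *tame* if $|h|\le C$ and $h\asymp1$ somewhere in $B$. By Jensen's formula it has $O(1)$ zeros $z$ in $10B$. Dividing them out and using Harnack's inequality gives
$$h(\theta)\asymp\prod_{z\in10B}|\theta-z|\qquad(\theta\in5B).\tag{1}$$

We need a gluing formula. Let $I$ and $J$ overlap in $\Gamma$, with $I$ on the left, and attach vectors to their four ends. For $g\in SL(2,\mathbb C)$,
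$$(a^{\mathsf T}gb)(a'^{\mathsf T}gb')-(a^{\mathsf T}gb')(a'^{\mathsf T}gb)=\det(a,a')\det(b,b').$$
Taking $g=A_\Gamma$ and using Lemma 2(b), we get on $U$
$$h_{I\cup J}\,h_\Gamma=\lambda\,h_Ih_J+O(R^Ce^{-c|\Gamma|}),\tag{2}$$
with a constant $\lambda\asymp1$.

A *box with buffer* $q\ge2\ell_0$ is an interval whose first and last $q$ sites are nonsingular and whose ends, with the default vectors, are good throughout $U$. Each end can be placed in any prescribed interval of length $Cq$. Indeed, that interval contains a long nonsingular stretch. Since $A_{[a,b]}(0,1)^{\mathsf T}=-A_{[a+1,b]}(1,0)^{\mathsf T}$, Lemma 2(a) shows that one of two consecutive sites there is a good left end. Right ends are treated in the same way.

We say that $(\theta,E)$ has a *$T$-mode in* $I$ if some unit vector $\psi$ supported in $I$ satisfies $\|(H_\theta-E)\psi\|\le e^{-T}$.

**Lemma 3.** Let $\Lambda$ be a box with buffer $q$, and let $(\theta,E)\in U$ with $\theta\in5B$.

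(a) The function $h_\Lambda(\cdot,E)$ is tame, and $|h_\Lambda|\,\|(H_\Lambda-E)^{-1}\|\le R^C$.

(b) At a zero of $f_\Lambda$ in $U$, the normalized null vector is $O(R^Ce^{-cj})$ at a site $j$ steps outward into either buffer.

(c) Let $T\ge c\log^2R$. A $T$-mode in $\Lambda$ implies $|h_\Lambda|\le e^{-T/2}$. Conversely, $|h_\Lambda|\le e^{-T}$ implies a $c\min(T,q)$-mode in $\Lambda$.

*Proof.* Part (a) follows from Lemma 2(b),(c) and Cramer's rule. For (b), the solution satisfying the boundary condition grows by a factor $\asymp a_\Gamma$ across the buffer $\Gamma$, by Lemma 2(a),(c). Now use Lemma 2(b). The first half of (c) follows from (a). For the second, (1) gives a zero within $e^{-cT}$ of $\theta$, and we use its null vector. ∎

## 4. The resonant orbits

A $d$-tuple $\zeta=(\zeta_1,\dots,\zeta_d)$ is an *$s$-model* at $E$ if the following holds for each $s\le\ell\le s^2$, with probability at least $1-s^{-4}$ in $p$. After deleting at most $C_0s$ points from each, the multisets
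$$Z^p_\ell(E)\qquad\text{and}\qquad\{\zeta_j-k\alpha:\ 1\le j\le d,\ 0\le k<\ell\}$$
can be matched with errors at most $e^{-c_0s}$. The constants $c_0,C_0$ are fixed by the next result.

**Proposition 4.** Let $E_1\in\frac12D_0$. There are monic polynomials in $\theta$, of total degree $d$, with bounded holomorphic coefficients on $|E-E_1|\le s^{-C}$, whose roots form an $s$-model at each such $E$. The matching errors are even at most $e^{-2c_0s}$.

Moreover, for each such $E$ and $\ell$, with probability at least $1-s^{-4}$, the multiset $Z^p_\ell(E)$ has $O(1)$ points in every disc of radius $s^{-C}$.

*Proof.* **Construction.** Take $R=s^3$ and $X=X_{t'}(E_1)$. Only $O(1)$ triples $x,x'\in X$, $|k|\le R$ satisfy $|x'-x-k\alpha|\le\rho/R$. By pigeonholing, choose $r\in[c\rho/R,\rho/R]$ and $s'\in[s,Cs]$ so that
$$|x'-x-k\alpha|\le r,\ |k|\le100s'\quad\Longrightarrow\quad|x'-x-k\alpha|\le r/100,\ |k|\le s'/10.$$
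This defines an equivalence relation on $X$. Let $Y$ be a set of representatives. For $|E-E_1|\le s^{-C}$, every point that is not $t'$-regular lies within $r/50$ of some $x+k\alpha$, with $x\in Y$ and $|k|\le s'/5$.

For each $x\in Y$, use the centre $(x,E_1)$ to choose a box $[-s',s']\subset\Lambda_x\subset[-2s',2s']$ with buffer $cs$. It is regular whenever $r/50<|\theta-x|\le r/2$, so $f_{\Lambda_x}$ has no zeros there. Its $O(1)$ zeros in $D(x,r/2)$ are therefore the roots of a monic polynomial holomorphic in $E$. Let $\zeta$ list all these roots, for $x\in Y$.

**Matching.** Fix $E$ and $\Lambda=[0,\ell-1]$. Let $\Gamma_\pm$ be the end segments of $\Lambda$ of length $\ell_0$. Choose a $\rho/R$-dense set of $R^C$ phases at which $\Lambda$ is regular. With probability at least $1-s^{-4}$, the functions $F^p_\Lambda$ and $F^p_{\Gamma_\pm}$ are $\asymp$ the corresponding matrix norms at all these phases. After normalization they are then tame at every centre.

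In particular, $Z=Z^p_\ell(E)$ has $O(1)$ points in each disc of radius $\rho/R$. So does $Z'=\{\zeta_j-k\alpha:0\le k<\ell\}$. Put $\varepsilon=e^{-c's}$ with $c'$ small. Each component $V$ of the $\varepsilon$-neighbourhood of $Z\cup Z'$ then contains $O(1)$ points and has diameter $O(\varepsilon)$. It suffices to show that all but $O(s)$ components contain equally many points of $Z$ and $Z'$.

Take a centre $\theta_0\in V$. Let $(x_i,k_i)\in Y\times[-R,R]$ be the pairs with $|\theta_0+k_i\alpha-x_i|\le r/10$. There are $O(1)$ of them, and the $k_i$ are more than $100s'$ apart. Discard $V$ if some $k_i$ is within $10s'$ of an endpoint of $\Lambda$, or if $10B$ contains a zero of $F^p_{\Gamma_\pm}$. This discards $O(s)$ components.

For a remaining $V$, keep only the $k_i\in\Lambda$. On $B'=D(\theta_0,r/20)$:

* both ends of $\Lambda$, with the vectors given by $p$, are good, by (1);
* all sites of $\Lambda$ outside the intervals $k_i+[-s'/5,s'/5]$ are $t'$-regular;
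* the points of $Z'$ are exactly the zeros of $\prod_if_{k_i+\Lambda_{x_i}}$.

The ends of $k_i+\Lambda_{x_i}$ are also good on $B'$. Here we use that the normalizations for the two nearby centres are comparable, by Lemma 2(b) at a common regular point.

Apply (2) at both ends of each $k_i+\Lambda_{x_i}$. Use overlaps inside that box, of length between $s'/4$ and $s'/2$, with a good inner end. The overlaps and the complementary pieces are regular on $B'$ and have good ends. Their functions $h$ are thus $\asymp1$ there, and
$$F^p_\Lambda/a_\Lambda=g\prod_ih_{k_i+\Lambda_{x_i}}+O(e^{-cs})\quad\text{on }B',$$
with $g$ holomorphic and $g\asymp1$. On $\partial V$ the product has modulus at least $R^{-C}\varepsilon^C$, by (1). Rouché's theorem gives equality of the counts. Finally, taking $\ell=s^2$ shows that $\zeta$ has exactly $d$ entries. ∎

**Lemma 5.** Let $\zeta$ be an $s$-model at $E\in\frac12D_0$.

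(a) Any $s_1$-model $\zeta'$ at $E$, with $s_1\ge s$, can be ordered so that $|\zeta_j'-\zeta_j-k_j\alpha|\le e^{-cs}$ with $|k_j|\le Cs_1$.

(b) Each $(\zeta_j,E)$ has a $cs$-mode in $[-Cs,Cs]$. Hence $|\operatorname{Im}\zeta_j|\ge c\operatorname{dist}(E,\Sigma)-e^{-cs}$.

(c) Suppose $\theta\in\mathbb S$ and $(\theta,E)$ has a $T$-mode in $I$, with $T\ge\log^2(s+|I|)$. Then $|\theta+k\alpha-\zeta_j|\le e^{-c\min(T,s)}$ for some $j$ and some $k$ within $C(s+|I|)$ of $I$.

*Proof.* (a) First let $s_1\le2s$. Take $\ell=\lceil3C_0s_1\rceil$ and a $p$ that works for both models. Join two indices if points of their orbits are matched to the same zero. Any $q$ indices have at least $q-2C_0s_1/\ell>q-1$ neighbours, so Hall's theorem gives the ordering. In general, pass through dyadic scales and sum the errors.

(b) For the constructed model this is Lemma 3(b), and (a) transfers it to other models. The inequality follows by comparing $H_{\zeta_j}$ with the self-adjoint operator $H_{\operatorname{Re}\zeta_j}$.

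(c) By (a) and translation, we may assume that $\zeta$ is the constructed model and $I\subset[0,s/10]$. With centre $(\theta,E)$, choose a box $I\subset\Lambda\subset[-s/5,s/5]$. By Lemmas 2 and 3(c), it is not regular at $(\theta,E)$. Thus $|\theta+k\alpha-x|\le r/50$ for some $x\in Y$ and $|k|\le2s'/5$. Then $I-k\subset\Lambda_x$, so $|h_{\Lambda_x}(\theta+k\alpha,E)|\le e^{-T/2}$. Apply (1). ∎

By (a), the multiset of imaginary parts of an $s$-model is within $e^{-cs}$ of a limit $\{y_j(E)\}$. The roots in Proposition 4 move by at most $(s^C|E-E'|)^{c}$ between $E$ and $E'$. Taking $s$ to be a small negative power of $|E-E'|$ shows that
$$\Phi(E)=\pi\sum_{i,j}|y_i(E)-y_j(E)|$$
is Hölder continuous. Since $P$ is invariant under conjugation, the conjugate of a model at $E$ is a model at $\bar E$.

## 5. Collisions propagate

Let $N$ be large, $S=\lfloor N^{1/10}\rfloor$, and $N^{1/2}\le n\le N$. Define the windows
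$$W_i=\{k\in\mathbb Z:\ |k-n|\le S(\log N)^i\}.$$
Only boundedly many $i$ will occur. The translations in Lemma 5 are absorbed by passing from one window to the next.

A pair $(i,j)$ in a model $\zeta$ is *$(T,W)$-resonant* if $|\zeta_j-\zeta_i-k\alpha|\le e^{-T}$ for some *offset* $k\in W$. All levels $T$ below exceed a fixed power of $N$, so the offset is unique among $|k|\le N^2$.

Fix an $S$-model $\xi(E)$ at each $E$, and let $\kappa(E;T,W)\le d^2$ count its resonant pairs.

**Proposition 6.** There are $\gamma\in(0,1/10]$ and a disc $D_1$ centred at $E_0$, depending only on $v,\alpha,E_0$, with the following property. Fix $\beta,\varepsilon>0$, let $N$ be large, and let $N^\varepsilon\le T\le S$. Suppose $\kappa(E;T,W_i)\ge\kappa$ on a subset of $D_1$ of $\beta$-content at least $e^{-T^\gamma}$. Then
$$\kappa(E;T^{1/2},W_{i+1})\ge\kappa\qquad\text{for every }E\in D_1.$$

*Proof.* Assume $\kappa\ge1$. We first prove a single step.

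*Claim.* Let $N^{\varepsilon/2}\le s\le S$ and $K_*(\beta)\le K\le s^{c_2}$. Let $D=D(E_1,K^{-C_4})$, with $E_1\in\frac14D_0$. Let $\mathcal O\subset[-2N,2N]$ be a union of at most $d^2$ intervals of length $s$. Suppose that on a set $G\subset D$ of $\beta$-content at least $e^{-K}$, some $s$-model has $\kappa$ pairs that are $(c_1s,\mathcal O)$-resonant. Then at every $E\in D$, every $s$-model has $\kappa$ pairs that are $(s/K^2,\mathcal O+[-Cs,Cs])$-resonant.

Here $c_1$ is fixed so that, under Lemma 5(a), a resonance at level $s$ in a larger model gives one at level $c_1s$ in an $s$-model. The constant $c_2$ is small and $C_4$ is large.

Let $\ell$ be a large constant multiple of $s$. Let $\mathcal B$ be the set of integers $b$ for which $[b\ell,(b+1)\ell)$ meets $\mathcal O+[0,\ell)$. Then $|\mathcal B|\le3d^2$. Consider the numbers
$$\max\{\log|2\sin\pi(z'-z-b\ell\alpha)|,\,-s\},\qquad z,z'\in Z^p_\ell(E),\ b\in\mathcal B.\tag{3}$$
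Let $\Psi^p(E)$ be their sum after omitting the $\lfloor(\kappa-\frac12)\ell\rfloor$ smallest.

No zero crosses $\partial\mathbb S$. So the zeros vary continuously with $E$, and they are locally holomorphic off a discrete set. Away from that set, $\Psi^p$ is locally a maximum of sums of subharmonic functions. Being continuous, it is subharmonic everywhere. So is its average $\Psi$ over $p$.

If the terms (3) are truncated at $-\log^2s$ instead, their full sum is
$$|\mathcal B|\ell^2\Phi(E)+O(\ell^{2-c}).$$
This follows by matching the zeros to a $\lceil\sqrt\ell\rceil$-model and using (F5). It holds outside a set of $p$ of probability $O(\ell^{-2})$, and such a set contributes only $O(\ell)$ to $\Psi$. For the other $p$,
$$\Psi^p(E)=|\mathcal B|\ell^2\Phi(E)+O(\ell^{2-c})-\Delta^p(E),$$
where $\Delta^p\ge0$ is the total amount by which the retained terms fall below $-\log^2s$.

We estimate $\Delta^p$ using an $s$-model, again neglecting probability $O(\ell^{-2})$. By the last assertion of Proposition 4, only $O(\ell)$ terms lie below $-\log^2s$. Only $O(s)\le\ell/10$ of them involve an unmatched zero. Matched zeros $z\approx\zeta_i-k_1\alpha$ and $z'\approx\zeta_j-k_2\alpha$ correspond to the pair $(i,j)$ with offset $k_2+b\ell-k_1$. A given pair and offset account for at most $\ell$ terms, and for at least $\ell-O(s)$ terms if the offset is in $\mathcal O$. Therefore:

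* On $G$, at least $(\kappa-\frac1{10})\ell$ terms are below $-cs$. Hence $\Delta^p\ge c\ell^2$.
* Where the conclusion of the Claim fails, at most $(\kappa-\frac9{10})\ell$ terms are below $-2s/K^2$. They are all omitted, so $\Delta^p\le C\ell^2/K^2$.

Put $u=\ell^{-2}\Psi-|\mathcal B|\Phi(E_1)-K^{-2}$. Hölder continuity of $\Phi$ and the choice of $c_2,C_4$ give $u\le0$ on $4D$ and $u\le-c$ on $G$. By (F4), $u\le-c/(C_\beta K)$ on $D$. But $u\ge-C/K^2$ wherever the conclusion fails. This proves the Claim for $K\ge K_*(\beta)$.

Now fix a large constant $K_*\ge K_*(1)$, and let $D_1=D(E_0,\frac12K_*^{-C_4})$. Take $\gamma<c_2/2$ with $1/\gamma\ge10$ an integer. Define
$$s_0=\lfloor T\rfloor,\quad K_0=2T^\gamma,\qquad s_{j+1}=\lfloor s_j/K_j^2\rfloor,\quad K_{j+1}=\max(K_*,\sqrt{K_j}),$$
stopping after the first step with $K_j=K_*$. Throughout, $s_{j+1}\ge cT^{1-4\gamma}\ge T^{0.55}$.

Pass to $s_0$-models by Lemma 5(a). Pigeonhole over the $N^C$ choices of offsets and of a disc $D(E_1,K_0^{-C_4})$ with $E_1\in D_1$. The Claim then applies with $s_0,K_0$.

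After step $j$, its conclusion holds on all of $D(E_1,K_j^{-C_4})$. Pass to $s_{j+1}$-models. There are at most $K_j^C$ choices for the next set $\mathcal O$. One of them works on a set of $1$-content at least $K_j^{-C}\ge e^{-K_{j+1}}$. So the Claim applies again, now with $\beta=1$.

The last disc contains $D_1$. The offsets have moved by $O(S+\sum s_j)=O(S)$ in total. Returning to $\xi(E)$ by Lemma 5(a) finishes the proof. ∎

### Weak resonances are usually strong

Fix a small $\varepsilon>0$, to be chosen in §7. The integers
$$\kappa_i=\min_{E\in D_1}\kappa(E;S^{\varepsilon^i},W_{10i})$$
are nondecreasing and lie in $[0,d^2]$. Choose $1\le i\le d^2+1$ with $\kappa_i=\kappa_{i+1}$, and put $Q=S^{\varepsilon^i}$. **From now on, $W_j$ denotes the former $W_{10i+j}$.**

For $Q^{2\varepsilon}\le T\le Q$, let $\mathcal E_T=\{E\in D_1:\kappa(E;T,W_9)>\kappa_i\}$. By Proposition 6, for every fixed $\beta$ and large $N$,
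$$\mathcal H^\beta(\mathcal E_T)<e^{-T^\gamma}.\tag{4}$$
At every energy in $D_1$ there are at least $\kappa_i$ pairs that are $(Q,W_0)$-resonant. Hence:
$$\text{for }E\in D_1\setminus\mathcal E_T,\text{ every }(T,W_9)\text{-resonant pair of }\xi(E)\text{ is }(Q,W_0)\text{-resonant.}\tag{5}$$

**Lemma 7.** Let $Q^{4\varepsilon}\le T\le T'\le Q$, $E\in D_1\setminus\mathcal E_{\sqrt T}$, and $\theta\in\mathbb T$. If $(\theta,E)$ has a $T'$-mode in $[-S,S]$ and a $T$-mode in $W_6$, then it has a $cT'$-mode in $W_1$. The same holds with $-W_6$ and $-W_1$.

*Proof.* Lemma 5(c) gives $|\theta+k\alpha-\xi_i|\le e^{-cT'}$ and $|\theta+k'\alpha-\xi_j|\le e^{-cT}$, with $|k|\le CS$ and $k'\in W_7$. By (5) and uniqueness of offsets, $k'-k\in W_0$ and $|\xi_j-\xi_i-(k'-k)\alpha|\le e^{-Q}$. So $|\theta+k'\alpha-\xi_j|\le2e^{-cT'}$, and Lemma 5(b) applies. On the left, use the pair $(j,i)$. ∎

## 6. Eigenvalue branches

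Put $\nu=40/\gamma$. Given a large $M$ and a real centre $(\theta_*,E_*)$ with $E_*\in\frac12D_1$, apply §3 with range $R=M^C$. Since there are $O(1)$ singular intervals, we can choose $M_1\ge M$ and $M_2=M_1^\nu\le R/2$ with no singular site in $M_1\le|k|\le2M_2$. Choose a box
$$[-M_2,M_2]\subset\Lambda\subset[-2M_2,2M_2],$$
whose buffers extend to $\pm M_1$. Let $I=B\cap\mathbb R$, an interval of length $M^{-C}$. A *branch* is one of the ordered eigenvalues $e(\theta)$ of $H_\Lambda(\theta)$, $\theta\in I$, with $|e(\theta_*)-E_*|\le\rho/2$. Branches are Lipschitz with constant $\|v'\|_\infty$. They have three further properties.

*Localization.* By Lemma 3(b), eigenvectors with eigenvalue within $\rho$ of $E_*$ satisfy $|\psi(k)|\le R^Ce^{-c(|k|-M_1)}$. So $(\theta,e(\theta))$ has a $cM_2$-mode in $\Lambda$.

*Separation* (as in [FSW]). Two such eigenvalues $E,E'$ differ by at least $e^{-CM_1}$. Indeed, the Wronskian of their normalized eigenvectors is at most $|E-E'|$. Transfer matrix bounds then make the eigenvectors proportional on $[-2M_1,2M_1]$, up to an error $e^{CM_1}|E-E'|$. That interval carries almost all their mass and they are orthogonal, so the error cannot be small.

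Consequently, there is $\delta=e^{-CM_1}$ such that each branch extends holomorphically, with bounded derivative, to $D(\theta,\delta)$ for every $\theta\in I$.

*Nonflatness.* By Lemma 3(a) and (1), for $E$ in the range of $e$,
$$\{\theta\in I:|e(\theta)-E|\le r\}\ \text{ is covered by }O(1)\text{ intervals of length }R^Cr^c.\tag{6}$$

**Lemma 8.** Suppose $N^{c(\varepsilon)}\le M$, $M_2\le Q$, and $Q^{4\varepsilon}\le T\le M_2^{1/2}$. Suppose $(\theta,e(\theta))$ has a $T$-mode in $W_6$ for a set $G\subset I$ of $\beta$-content at least $e^{-T^{\gamma/4}}$. Then it has an $M_2^{1/2}$-mode in $W_2$ for every $\theta\in I$.

We then call $e$ *right-paired*. The same statement with $-W_6$ and $-W_2$ defines *left-paired* branches.

*Proof.* By (6), and (4) with exponent $c\beta$, the set $e^{-1}(\mathcal E_{\sqrt T})$ has $\beta$-content at most $R^Ce^{-T^{\gamma/2}}$. Remove it from $G$. At the remaining points, Lemma 7 gives a $cM_2$-mode in $W_1$. Some interval of length $\delta/10$ contains a set $G'$ of these points with content at least $e^{-M_2^{1/4}}$.

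Take $\theta_0\in G'$. Apply §3 with range $3N$ and centre $(\theta_0,e(\theta_0))$, and choose a box $W_1\subset\Lambda'\subset W_2$ with buffer $S$. Since $\delta$ is smaller than any fixed power of $1/N$, the function $h_{\Lambda'}(\theta,e(\theta))$ is holomorphic and bounded by $1$ on $D(\theta_0,\delta)$. On $G'$ its modulus is at most $e^{-cM_2}$.

By (F4), its modulus is at most $\exp(-c_\beta M_2^{3/4})$ on $D(\theta_0,\delta/4)$. Lemma 3(c) gives an $M_2^{1/2}$-mode in $W_2$ throughout $I\cap D(\theta_0,\delta/4)$.

Now repeat with $T=M_2^{1/2}$, taking for $G$ any interval of length $\delta/10$ on which the conclusion is known. This is allowed because $T^{\gamma/4}=M_1^5$. Each repetition extends the conclusion by at least $\delta/10$ within $I$, with no loss in level. It therefore holds on all of $I$. ∎

## 7. Double resonances are rare

For $N^{1/2}\le|n|\le N$, let $\mathcal D_{N,n}$ be the set of $\theta\in\mathbb T$ such that, for some real $E\in\frac14D_1$, the pair $(\theta,E)$ has $S^{1/2}$-modes in both $[-S,S]$ and $n+[-S,S]$.

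**Proposition 9.** There is $\delta_0>0$ such that, for every $\beta\in(0,1]$ and all large $N$,
$$\mathcal H^\beta(\mathcal D_{N,n})\le e^{-N^{\delta_0}}\qquad(N^{1/2}\le|n|\le N).$$

*Proof.* By translation, assume $n>0$. Suppose the bound fails, and put $m=\lfloor Q^{\sqrt\varepsilon}\rfloor$.

The new scales and levels introduced below lie between $m^c$ and $m^C$, with constants independent of $\varepsilon$. We fix $\varepsilon$ so small that they lie in $[Q^{4\varepsilon},Q^{1/2}]$. We then fix $\delta_0$ so that $N^{\delta_0}\le m^{\gamma/10}$ for every possible $Q$.

**Step 1: an interval of resonant energies.** Let $\theta\in\mathcal D_{N,n}$, with energy $E$. Apply Lemma 5(c) and then 5(b) to an $m$-model. After translating $\theta$ by some $k\alpha$ with $|k|\le CS$, we obtain a $cm$-mode in $[-Cm,Cm]$. The other mode now lies in $W_1$.

Use §6 with $M=m$. Then $E$ is within $e^{-cm}$ of a branch. Pigeonhole over $k$, the centre and the branch, which gives $N^C$ choices in all. Lemma 8 with $T=m^{1/2}$ shows that some branch is right-paired.

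By (6), its range is an interval $J$ of length at least $m^{-C}$. For every $E\in J$, some real $\theta$ has $m$-modes in both $[-S,S]$ and $W_2$.

**Step 2: sheets.** Apply Proposition 4 with $s=m$ at the midpoint of $J$. Truncate the Taylor series of the coefficients at degree $m^2$. On half the disc the roots still form $m$-models, and they are now algebraic functions with $O(m^2)$ branch points.

So there is a disc $\Delta$, with real centre, radius at least $m^{-C}$ and $\Delta\cap\mathbb R\subset J$, such that the roots are holomorphic functions $\zeta_1,\dots,\zeta_d$ on $10\Delta$. We call them *sheets*. Their first two derivatives are $O(m^C)$ on $9\Delta$.

Let $k_{ij}$ minimize $|\zeta_j-\zeta_i-k\alpha|$ at the centre of $\Delta$, among $|k|\le N^2$. Consider the $O(1)$ holomorphic functions
$$\zeta_i(E)-\overline{\zeta_i(\bar E)},\qquad\zeta_j'-\zeta_i',\qquad\sin\pi(\zeta_j-\zeta_i-k_{ij}\alpha).\tag{7}$$
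By pigeonholing, there is $\mu\ge m^c$ with $\mu^\nu\le m^{1/2}$ such that each has supremum on $\Delta$ either at most $e^{-\mu^\nu}$ (*small*) or at least $e^{-\mu}$ (*large*).

A large function has $O(\mu)$ zeros in $4\Delta$. Choose a disc $\Delta'\subset\frac12\Delta$ with real centre, whose radius and distance from these zeros are at least $m^{-C}$. Dividing out the zeros and applying Harnack's inequality shows that every large function has modulus at least $e^{-\mu^2}$ on $\Delta'$.

When the corresponding function in (7) is small, we say respectively that sheet $i$ is *real*, that $i,j$ are *parallel*, or that $i,j$ *coincide with offset* $k_{ij}$. The dichotomy makes parallelism an equivalence relation. Coinciding sheets are parallel, and if one is real, so is the other. Together with the Diophantine condition, it also gives:

> **(P)** If $i,j$ are parallel, $|k|\le N^2$, and $|\zeta_j-\zeta_i-k\alpha|\le e^{-\mu^3}$ somewhere in $\Delta'$, then they coincide with offset $k$.

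For a real sheet put $x_i=\operatorname{Re}\zeta_i$ on $\Delta'\cap\mathbb R$. For $\eta\in[e^{-\mu^3},2e^{-\mu^3}]$,
$$\operatorname{Im}\zeta_i(E+\mathrm i\eta)=\eta\,x_i'(E)+O(\eta^{3/2}).\tag{8}$$
Lemma 5(b) implies $|x_i'|\ge c$. The *slope* $\sigma_i=1/x_i'$ therefore has constant sign, and $m^{-C}\le|\sigma_i|\le C$. Parallel real sheets have slopes within $Ce^{-\mu^\nu}$. Nonparallel real sheets satisfy
$$|\sigma_i-\sigma_j|\ge e^{-2\mu^2}.\tag{9}$$
So the parallel classes of real sheets are ordered by slope, independently of $E$.

**Step 3: both signs occur.** Call $(i,j)$ a *couple* if the sheets coincide with offset in $W_8$. We then say that $i$ *looks right* and $j$ *looks left*. We show that there are real couples of both positive and negative slope.

Put $T=\mu^{\nu/2}$. Let $\mathcal E'$ be the set of $E\in\frac14\Delta'$ at which $|\zeta_j-\zeta_i-k\alpha|\le e^{-\mu^{10}}$ for some nonparallel $i,j$ and $|k|\le N^2$. For each triple $(i,j,k)$, this set has $1$-content below $e^{-\mu^7}$. Otherwise (F4) and Cauchy's estimate would contradict the lower bound on $\zeta_j'-\zeta_i'$. With (4), the set $\mathcal E=\mathcal E_T\cup\mathcal E'$ has $1$-content at most $e^{-\mu^6}$.

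At any $E\in\frac14\Delta'\setminus\mathcal E$, Lemma 5(a) identifies the couples with the $(Q,W_0)$-resonant pairs of $\xi(E)$. One direction is (5). The other follows from the definition of $\mathcal E'$ and (P). In particular, all couples have offsets in $W_1$. Taking such an $E$ real, Step 1 and Lemma 5(c) show that a real couple exists.

For $E\in D_1\setminus\mathcal E_T$ with $\operatorname{dist}(E,\Sigma)\ge e^{-\mu^4}$, define
$$\chi(E)=\sum\operatorname{sign}\operatorname{Im}\xi_i(E),$$
summing over the $(Q,W_0)$-resonant pairs $(i,j)$.

At two such energies within $e^{-S}$ of each other, the models agree up to a permutation, translations by $k\alpha$ with $|k|\le CS$, and errors $e^{-cS}$. This follows from Proposition 4 and Lemma 5(a). By (5) the resonant pairs correspond, and by Lemma 5(b) the signs agree. So $\chi$ is constant along any path in its domain.

For the same reason, at a real $E\notin\mathcal E_T$, conjugation permutes the resonant pairs and reverses their imaginary parts, up to $e^{-cS}$. Thus $\chi=0$ at real points of its domain.

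By (F6), $\frac12D_1$ contains a fixed real interval at positive distance from $\Sigma$. Choose $E''$ in that interval and a real $E'\in\frac18\Delta'$, both outside $\operatorname{Re}\mathcal E$. Choose $\eta\in[e^{-\mu^3},2e^{-\mu^3}]$ outside $\operatorname{Im}\mathcal E$. Following the path
$$E''\to E''+\mathrm i\eta\to E'+\mathrm i\eta$$
gives $\chi(E'+\mathrm i\eta)=0$.

For a nonreal sheet, $|\operatorname{Im}\zeta_i(E')|\ge\frac12e^{-\mu^2}$, so its sign is the same at $E'$ and $E'+\mathrm i\eta$. The nonreal couples therefore cancel, by conjugation at $E'$. By (8), the signs of the slopes of the real couples sum to zero. Since a real couple exists, both signs occur.

**Step 4: an extremal crossing.** Among the parallel classes containing a real couple, take the one of largest slope. In it choose a sheet $\zeta_+$ such that

> $\zeta_+$ looks left, and no sheet coinciding with it with offset $|k|\le n/4$ looks right.

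To find it, start with any left-looking sheet in the class. If the condition fails, move to the right partner of the offending sheet. Each move increases the total offset by at least $n/2$ and at most $2n$. If $d$ moves were possible, a sheet would recur. That would give $\operatorname{dist}(k\alpha,\mathbb Z)\le Ce^{-\mu^\nu}$ for some $0<k\le CN$, which is impossible.

Symmetrically, in the class of smallest slope choose a right-looking sheet $\zeta_-$ such that no sheet coinciding with it with offset $|k|\le n/4$ looks left.

By Step 3, $\sigma_+>0>\sigma_-$, so $(x_+-x_-)'\ge c$. By the discrepancy bound in (F5), there are a real $E_*\in\frac12\Delta'$ and $|k_*|\le m^C$ with
$$\theta_*:=x_+(E_*),\qquad\theta_*+k_*\alpha=x_-(E_*)\pmod1.$$
From now on, slopes are evaluated at $E_*$.

For each $j$, at most one $|k|\le N^2$ has $|\theta_*+k\alpha-\zeta_j(E_*)|\le e^{-\mu}$. Choose $w=\exp(-4^l\mu^3)$, with $0\le l\le d$, so that none of these distances lies in $(w^2,w^{1/2}]$. Taylor's formula then gives:

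> **(X)** Suppose $\theta,E$ are real, $|\theta-\theta_*|+|E-E_*|\le Cw$, and $|\theta+k\alpha-\zeta_j(E)|\le e^{-cm}$ with $|k|\le N^2$. Then sheet $j$ is real, $|\theta_*+k\alpha-\zeta_j(E_*)|\le w^2$, and
> $$E-E_*=\sigma_j(\theta-\theta_*)+O(w^{3/2}).$$

Apply §6 at $(\theta_*,E_*)$ with $M=|k_*|+m^2$, obtaining a box $\Lambda$ and its branches.

**Step 5: the contradiction.** For $\theta\in[\theta_*+w,\theta_*+2w]$, solve $x_+(E)=\theta$. The sheet $\zeta_+$ is real and looks left. So by Lemma 5(b), $(\theta,E)$ has $\frac12\mu^\nu$-modes in $[-Cm,Cm]$ and in $-W_2$. In particular, $E$ is within $e^{-\mu^\nu/2}$ of a branch.

One branch $e_+$ serves for a set of $\theta$ of $1$-content at least $w/m^C\ge e^{-T^{\gamma/4}}$. By Lemma 8 it is left-paired. At a point $\theta_+$ of that set,
$$e_+(\theta_+)=E_*+\sigma_+(\theta_+-\theta_*)+O(w^{3/2}).$$
In the same way, solving $x_-(E)=\theta+k_*\alpha$ gives a right-paired branch $e_-$ and a point $\theta_-\in[\theta_*-2w,\theta_*-w]$ with
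$$e_-(\theta_-)=E_*+\sigma_-(\theta_--\theta_*)+O(w^{3/2}).$$
Both branches stay within $Cw$ of $E_*$ on $[\theta_-,\theta_+]$.

Now examine $e_-$ at $\theta_+$. It has $m$-modes in $\Lambda$ and in $W_2$. Lemma 5(c) gives $(i,k)$ and $(j,k')$, with $|k|\le CS$ and $k'\in W_3$, to both of which (X) applies. Thus $|\sigma_i-\sigma_j|\le Cw^{1/2}$, and the two sheets are parallel by (9). By (P) they form a couple, so $i$ looks right.

If sheet $i$ were parallel to $\zeta_+$, then (X) and (P) would make them coincide with offset $k$. This is excluded by the choice of $\zeta_+$. Maximality of $\sigma_+$ and (9) therefore give $\sigma_i\le\sigma_+-e^{-2\mu^2}$. Hence
$$e_-(\theta_+)-e_+(\theta_+)\le-we^{-2\mu^2}+O(w^{3/2})<0.$$

Symmetrically, at $\theta_-$ the branch $e_+$ follows a left-looking sheet of slope at least $\sigma_-+e^{-2\mu^2}$. Since $\theta_--\theta_*\le-w$, this gives $e_+(\theta_-)<e_-(\theta_-)$.

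So two ordered eigenvalues of $H_\Lambda(\theta)$ exchange order between $\theta_-$ and $\theta_+$. This is impossible. ∎

## 8. Proofs of the theorems

**Proof of Theorem 1.** Cover $\{L>0\}$ by countably many discs $\frac14D_1$. For each, take the set
$$\limsup_{N\to\infty}\ \bigcup_{N^{1/2}\le|n|\le N}\mathcal D_{N,n},$$
and let $\mathcal X$ be the union of these sets. By Proposition 9, $\mathcal X$ has zero $\beta$-content for every $\beta$. So it has Hausdorff dimension zero.

Let $\theta\notin\mathcal X$, and let $u\ne0$ be a polynomially bounded solution with real energy $E\in\frac14D_1$. Apply §3 with centre $(\theta,E)$ and range $2N$.

Each of $\pm[S/2,S]$ contains a box of length at least $cS$ without singular sites. For such a box $h\asymp1$, by Lemma 2. Cramer's rule and the Poisson formula show that $u=O(e^{-cS})$ at its two middle sites. Cutting $u$ off there gives a $cS$-mode in $[-S,S]$.

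Since $\theta\notin\mathcal X$, for large $N$ there is no $S^{1/2}$-mode in $k+[-S,S]$ whenever $N^{1/2}\le|k|\le N$. For such $k$, choose a box with buffer $cS$ such that
$$k+[-S/2,S/2]\subset\Lambda\subset k+[-S,S].$$
Lemma 3(c) gives $|h_\Lambda(\theta,E)|\ge e^{-S^{2/3}}$. The exceptional set in (F1) is shorter than $\rho$, so $\log a_\Lambda\ge|\Lambda|L(E)-o(S)$. Cramer's rule, the upper bound in (F1) and the Poisson formula now give
$$|u(k)|\le e^{-(L(E)-o(1))|k-k'|}\,|u(k')|$$
for some $k'$ with $S/2\le|k-k'|\le S+1$.

Start at $|k|=\lfloor N/2\rfloor$. Iterate until leaving $N^{1/2}\le|k|\le N$, or for $N$ steps. Polynomial boundedness gives $|u(k)|\le e^{-(L(E)-o(1))|k|}$. The matching lower bound for $|u(k)|+|u(k+1)|$ follows from the upper bound in (F1) and $\det A=1$.

By Schnol's theorem, spectral measures are carried by energies with a nonzero polynomially bounded solution. In $\{L>0\}$ these are all eigenvalues, so the spectrum there is pure point. ∎

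**Proof of Theorem 2.** The density of states is the phase average of spectral measures. By Theorem 1, it suffices to show that for every Lebesgue null set $Z\subset\{L>0\}$, almost every $H_\theta$ has no eigenvalue in $Z$.

Fix $A>0$ and a compact interval in some $\frac14D_1$. Let $\mathcal K$ be the set of real normalized eigenpairs $(\theta,E,\psi)$ with $E$ in that interval and $|\psi(k)|\le Ae^{-|k|/A}$. It is compact in $\mathbb T\times\mathbb R\times\ell^2$, and countably many such sets suffice. On $\mathcal K$ put
$$\sigma=\sum_kv'(\theta+k\alpha)\psi(k)^2.$$
For two points of $\mathcal K$,
$$(E'-E)\langle\psi,\psi'\rangle=\langle\psi,(H_{\theta'}-H_\theta)\psi'\rangle.$$
So near any point with $\sigma\ne0$, the phase is a Lipschitz function of the energy. Such points with $E\in Z$ account for a null set of phases.

It remains to show that the points with $\sigma=0$ also account for a null set of phases. Suppose not, and use §6 with $M$ large. The restriction of $\psi$ to $\Lambda$, normalized, is a $c_AM_2$-mode. By separation, it is within $e^{-c_AM_2/2}$ of the eigenvector of a branch.

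Pigeonhole over the centre and the branch, and apply the Hellmann–Feynman formula. Some branch then has $|e'|\le Ce^{-c_AM_2/2}$ on a subset, of content at least $e^{-CM_1}$, of an interval of length $\delta/10$. By (F4), $|e'|\le e^{-c_A'M_2/M_1}$ on that whole interval. This contradicts (6). ∎

## Appendix: proof of (F6)

The argument adapts the crossing construction of [GS3, HSY]. Fact (F6) was used only in Step 3 of §7, which is not used here.

Suppose $\Sigma\cap\{L>0\}$ contains an open interval. Choose $E_0$ in it with minimal acceleration. Then $\omega$ is constant at nearby real energies. It is positive, because spectral energies are not uniformly hyperbolic.

Apply Jensen's formula to $F^p_\ell$, average over $p$, and let $\ell=s^2\to\infty$. The model property gives
$$L(E,y)=\pi\sum_j|y-y_j(E)|+\mathrm{const}(E),\qquad|y|\le y_0.$$
For real $E$ near $E_0$, the one-sided slopes at $0$ are $\pm\pi d$. So all $y_j(E)$ vanish.

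On the connected set $\mathbb C\setminus\Sigma$ the cocycle is uniformly hyperbolic, so the slope at $0$ is constant there. By evenness at real energies, that slope is zero. With Lemma 5(b), this shows that the $y_j(E)$ take both signs for nonreal $E$.

Construct sheets near $E_0$ as in Step 2, with $m$ large and $N$ a large fixed power of $m$. All sheets are real, and by (8) both signs of slope occur. Cross any two of opposite signs as in Step 4, obtaining $\theta_*,E_*,w,\Lambda$ and property (X).

By Lemma 5(b), at $\theta_*\pm w$ there are branches with values $E_*+|\sigma_\pm|w+O(w^{3/2})$. Let $e$ be the higher of the two branches. Then $e(\theta_*\pm w)\ge E_*+m^{-C}w$. But $e(\theta_*)=E_*+O(w^{3/2})$, by Lemma 5(c) and (X). So the minimum of $e$ on this interval is attained at some $\theta_1$ at distance at least $m^{-C}w$ from the endpoints.

Put $\eta_1=e^{-M_1^2}$ and $E=e(\theta_1)-\eta_1$. By Lemma 3(a) and (1), $f_\Lambda(\cdot,E)$ has a zero $z$ within $R^C\eta_1^c$ of $\theta_1$. Minimality and separation give
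$$\operatorname{dist}\big(E,\operatorname{spec}H_\Lambda(\operatorname{Re}z)\big)\ge\eta_1,$$
so $|\operatorname{Im}z|\ge c\eta_1$. On the other hand, $(z,E)$ has a $cM_2$-mode in $\Lambda$. Since all $y_j(E)$ vanish, Lemma 5(c) with $s=M_2$ gives $|\operatorname{Im}z|\le e^{-cM_2}$. This is a contradiction. ∎
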